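\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{A sharp lower bound for the open state spaces of affine Landau-Ginzburg B-models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp lower bound for the number of open string states between two B-branes in an affine Landau-Ginzburg model. It comes from an inequality for arbitrary finite free complexes, bounded or periodic, over an $n$-dimensional regular local ring containing a field. If the differential has entries in an ideal $I$ of finite colength, then the homology has length at least $E_n/(2^n n!)$ times the rank times the multiplicity of $I$, where $E_n$ is the $n$th Euler zigzag number. The constant is optimal in every dimension and every characteristic. The same method gives sharp constraints on the Jordan types of nilpotent operators, which we apply to the closed state space.
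\end{abstract}

\tableofcontents

\section{Introduction}

An affine Landau-Ginzburg B-model is specified by a smooth affine variety $X$ together with a function $W$. Its boundary conditions, or B-branes, are matrix factorizations: $\Z_2$-graded vector bundles $M$ with an odd endomorphism $D_M$ whose square is $W$. The theory has two kinds of states. The open states stretching from $M$ to $M'$ are the homology of the complex $\Hom(M,M')$, and the closed states are the homology of $(\Omega^\bullet_X, dW\wedge)$.

The relationship between the two is well understood. Segal \cite{segal} gave an explicit quasi-isomorphism from the Borel-Moore Hochschild complex of the category of branes to the complex of closed states, and for isolated singularities Dyckerhoff \cite{dyckerhoff} computed the ordinary Hochschild homology. The Cardy condition, proved by Polishchuk and Vaintrob \cite{PV}, then expresses the Euler characteristic of $\Hom(M,M')$ as a pairing of two closed states. However, this Euler characteristic is frequently zero. For isolated singularities in odd dimensions it always is. So it leaves open a basic question: how many open states must there be?

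There is an easy answer in terms of ranks. Suppose that $X$ has dimension $n$, and that $D_M$ and $D_{M'}$ both vanish at some point. Then there are at least $2^{-n}\rk M\,\rk M'$ states. This takes no account of how strongly the differentials vanish. The entries of $D_M$ and $D_{M'}$ act as a potential confining the string, and one expects the number of states to grow with the volume of the region where this potential is small. The algebraic version of that volume is the Hilbert-Samuel multiplicity $e(I)$ of the ideal $I$ generated by the entries.

In this paper we prove the corresponding lower bound, and find the best constant. Define numbers $\epsilon_n = E_n/n!$ by
$$\sec z+\tan z = \sum_{n\geq 0}\epsilon_n z^n = 1+z+\tfrac12 z^2+\tfrac13 z^3+\tfrac5{24}z^4+\dots$$
Let $(R,\m)$ be a regular local ring of dimension $n$ containing a field, and let $F$ be a finite free $R$-module with a square-zero endomorphism whose entries lie in an $\m$-primary ideal $I$. We show (Theorem \ref{mainthm}) that
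\begin{equation}\label{introineq}
\ell(H(F))\;\geq\; \frac{\epsilon_n}{2^n}\,\rk(F)\,e(I).
\end{equation}
The constant is a little larger than $\pi^{-n}$. It cannot be improved over any such ring, even if we only allow bounded complexes. It is also optimal for open state spaces (Corollary \ref{opencor}), where it is approached by an explicit pair of branes for the Fermat superpotential.

If $F$ is graded, with all its generators in one degree and all its entries in another, then one can get a bound of this shape from Euler characteristics of graded pieces. In general there is no grading, and it does not help to degenerate $F$ to its leading terms, because homology can only grow under specialization. The main idea of this paper is to deform in the opposite direction. After pulling back along a high power of Frobenius, we add a term to the differential which has slightly \emph{lower} order than all of its entries. This term comes from a generalized Clifford algebra, and its homology is concentrated in so narrow a range of degrees that the original differential cannot disturb it. So the homology of the deformed complex can be computed exactly, and it bounds the homology that we started with from below.

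The argument applies just as well to an operator $T$ with $T^L=0$ for any $L\geq 2$, and gives a sharp lower bound for the cokernel of each power of $T$ (Theorem \ref{jordanthm}). Taking $T$ to be multiplication by $W$ on the Jacobi ring, we get inequalities for the closed state space.

Several of our ingredients are borrowed. Estimating Frobenius colengths by volumes of slabs in a cube is a method of Watanabe and Yoshida \cite{WY}. The numbers $\epsilon_n$ were found by Gessel and Monsky \cite{GM} in the limiting Hilbert-Kunz multiplicities of quadrics, using the Han-Monsky calculus of Jordan blocks \cite{HM}. We use the analogue of that calculus at a root of unity, which goes back at least to Cibils \cite{cibils}. The use of generalized Clifford algebras to factorize forms is classical \cite{childs, BH}. The closest earlier inequalities that we know are those of Iyengar, Ma and Walker \cite{IMW}, who relate Euler characteristics, Betti numbers and multiplicities for complexes whose length equals the dimension of the ring. Our complexes may be arbitrarily long or periodic, and their Euler characteristic may vanish.

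There is a companion problem, which is to bound the rank of a brane from below. Buchweitz, Greuel and Schreyer \cite{BGS} conjectured that a non-trivial brane at an isolated singularity has total rank at least $2^{\lceil n/2\rceil}$ (see \cite{BW} for a recent account). We do not prove this conjecture. We only obtain a weaker bound in characteristic two, involving a ratio of multiplicities, by combining (\ref{introineq}) with the Tate construction used by VandeBogert \cite{vdb}.

The paper is organized as follows.

Section 2.1 recalls some facts on differential modules and multiplicities. In Section 2.2 we construct the operator that we use for our deformation, and prove that its Jordan type is rigid. In Section 2.3 we deduce the two main inequalities, and in Section 2.4 we show that they are sharp.

In Section 3 we return to Landau-Ginzburg models, and treat in turn the open state spaces, the closed state space, and the ranks of branes.

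\section{Differential modules and nilpotent operators}

Throughout this section $(R,\m)$ is a regular local ring of dimension $n\geq 1$ that contains a field. Lengths and multiplicities are unchanged by completing and by extending the coefficient field. So in proving inequalities we may assume that $R=k[[x_1,\dots,x_n]]$ with $k$ algebraically closed.

\subsection{Differential modules and multiplicities}

\begin{defn} \cite{ABI} A \emph{differential module} is an $R$-module $F$ with an endomorphism $D$ such that $D^2=0$. Its homology is $H(F)=\ker D/\im D$, and we write $h(F)$ for the length of $H(F)$, which may be infinite.
\end{defn}

A bounded complex or a $\Z_2$-graded complex becomes a differential module when we add its terms together. Then $\rk F$ is the total rank, and $h(F)$ is the total length of the homology. We say that an endomorphism of a free module $F$ \emph{has entries in} an ideal $I$ if its image lies in $IF$.

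Let $I$ be an $\m$-primary ideal. An ideal $J\subset I$ is a \emph{reduction} of $I$ if $I^{t+1}=JI^t$ for some $t\geq 1$. In that case
\begin{equation}\label{reduction} I^q\subset J^{q-t}\qquad\mbox{for all } q\geq t. \end{equation}
When the residue field is infinite, $I$ has a reduction $J=(y_1,\dots,y_n)$ generated by a system of parameters, and then $e(I)=e(J)=\ell(R/J)$. See \cite[Ch. 8 and 11]{HS}.

\begin{lem}\label{cutlem} If $F$ is a finite free differential module and $J$ is generated by a system of parameters, then $h(F/JF)\leq 2^n h(F)$.
\end{lem}
\begin{proof} If $y$ is a non-zero-divisor on a differential module $G$, then the homology sequence of $0\to G\to G\to G/yG\to 0$ gives $h(G/yG)\leq 2h(G)$. Apply this $n$ times.
\end{proof}

We'll also need the perturbation lemma (e.g. \cite{crainic}). Suppose that $(C,\delta)$ is contracted onto its homology $H$, by an inclusion $\iota$, a projection $\rho$, and a homotopy $\kappa$ with $1-\iota\rho=\delta\kappa+\kappa\delta$. If $(\delta+\eta)^2=0$ and $1+\kappa\eta$ is invertible, then $(C,\delta+\eta)$ is homotopy equivalent to $H$ with the differential
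\begin{equation}\label{hpl} \rho\,\eta\,(1+\kappa\eta)^{-1}\iota. \end{equation}

\subsection{Some linear algebra at a root of unity}

Fix integers $L\geq 2$ and $m\geq 1$ such that
$$N:=Lm+1$$
is invertible in $k$. For a given $L$ this holds for at least one of any two consecutive values of $m$. Let $\zeta\in k$ be a primitive $N$th root of unity.

\subsubsection{Centred modules}

Let $V$ be a finite-dimensional $\Z$-graded vector space with an operator $\theta$ of degree 1 such that $\theta^N=0$. It splits into homogeneous Jordan blocks, uniquely up to isomorphism. A block of size $s$ occupies $s$ consecutive degrees, and we call their average its \emph{midpoint}.

\begin{defn} We say that $V$ is \emph{centred at} $c\in\frac12\Z$ if every block of size less than $N$ has midpoint $c$.
\end{defn}

There is no condition on the blocks of size $N$. A direct summand of a centred module is centred at the same point.

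Let $V_s$ be the block of size $s$ occupying degrees $0,\dots,s-1$. We make $\theta$ act on tensor products by the rule
\begin{equation}\label{tensor} \theta(v\otimes w)=\theta v\otimes w+\zeta^{|v|}\,v\otimes\theta w. \end{equation}
This rule is associative. The next lemma is a form of the quantum Clebsch-Gordan formula \cite{cibils}. We give the proof because we need to keep track of degrees, and to allow any characteristic.

\begin{lem}\label{centredlem} If $1\leq q\leq N$, then $V_q^{\otimes n}$ is centred at $n(q-1)/2$.
\end{lem}
\begin{proof}
We first decompose $V_2\otimes V_s$ for $s\leq N$. Write $v_i$ for the basis vector of degree $i$ in either factor, and put $[i]=1+\zeta+\dots+\zeta^{i-1}$. Then
$$\theta^i(v_0\otimes v_0)=v_0\otimes v_i+[i]\,v_1\otimes v_{i-1},\qquad \theta^i(v_1\otimes v_0)=\zeta^i\,v_1\otimes v_i.$$
So $v_0\otimes v_0$ and $v_1\otimes v_0$ generate, and there are at most two blocks, beginning in degrees 0 and 1. Also $\theta^N=0$, since $[N]=0$.

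If $s=N$ the total dimension is $2N$, so both blocks have size $N$. If $s<N$ then $[s]\neq 0$, so the first block is $V_{s+1}$. The remaining $s-1$ dimensions occupy degrees $1,\dots,s-1$. In this case each block has midpoint $s/2$.

It follows that if $V$ is centred at $c$ then $V_2\otimes V$ is centred at $c+\frac12$, so $V_2^{\otimes a}$ is centred at $a/2$. It also follows that $V_q$ is a summand of $V_2^{\otimes(q-1)}$. Hence $V_q^{\otimes n}$ is a summand of $V_2^{\otimes n(q-1)}$.
\end{proof}

\begin{lem}\label{windowlem} Let $V$ be centred at $c$, and let $0<b<N$.
\begin{enumerate}
\item The space $\ker\theta^b/\im\theta^{N-b}$ lives in degrees between $c-\frac{b-1}{2}$ and $c+\frac{N-b-1}{2}$.
\item Let $B$ be a set of $b$ consecutive integers whose midpoint is at distance at most $\frac12$ from $c$. Then $\dim\coker\theta^b$ is the dimension of the part of $V$ with degrees in $B+N\Z$.
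\end{enumerate}
\end{lem}
\begin{proof}
We can treat each block separately. A block of size $N$ contributes nothing to (1), and contributes $b$ to both sides of (2).

Take a block of size $s<N$, with basis $v_0,\dots,v_{s-1}$, so that $v_i$ has degree $c+i-\frac{s-1}{2}$. The vector $v_i$ contributes to (1) only if $s-b\leq i\leq N-b-1$. Adding these inequalities to $0\leq i\leq s-1$ gives
$$s-b\;\leq\; 2i\;\leq\; s+N-b-2,$$
which is the stated range.

For (2), the set of degrees of the block either contains $B$ or is contained in it, and it meets no other translate of $B$ by $N\Z$. So both sides equal $\min(s,b)$.
\end{proof}

\subsubsection{The Fermat operator}

Let $\Gamma$ be the generalized Clifford algebra with generators $\gamma_1,\dots,\gamma_n$ and relations
$$\gamma_i^N=1,\qquad \gamma_j\gamma_i=\zeta\gamma_i\gamma_j\quad (i<j).$$
It has dimension $N^n$. Put $A=k[y_1,\dots,y_n]$, and let $\theta$ act on $A\otimes\Gamma$ as left multiplication by $\sum y_i\gamma_i$. The quantum binomial theorem gives
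$$\theta^N=y_1^N+\dots+y_n^N.$$
For $1\leq q\leq N$ put $A_q=A/(y_1^q,\dots,y_n^q)$. Then $\theta^N=0$ on $A_q\otimes\Gamma$, which we grade by the degree in $y$.

Write $\gamma^\alpha=\gamma_1^{\alpha_1}\cdots\gamma_n^{\alpha_n}$. For any $v\in\Gamma$, the operator $y_j\gamma_j$ acts on $y^\alpha\otimes\gamma^\alpha v$ by increasing $\alpha_j$ by one and multiplying by $\zeta^{\alpha_1+\dots+\alpha_{j-1}}$. This is exactly the rule (\ref{tensor}). So $A_q\otimes\Gamma$ is a sum of $N^n$ copies of $V_q^{\otimes n}$, and by Lemma \ref{centredlem} it is centred at
$$c=n(q-1)/2.$$

Now we break $\theta^N$ into $L$ nearly equal factors.

\begin{defn} Let $\Theta=\Theta_0\oplus\dots\oplus\Theta_{L-1}$, where each $\Theta_i$ is a copy of $A\otimes\Gamma$. The \emph{Fermat operator} $g$ on $\Theta$ has components
$$\theta^m:\Theta_i\to\Theta_{i+1}\quad(0\leq i<L-1),\qquad \theta^{m+1}:\Theta_{L-1}\to\Theta_0.$$
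\end{defn}

It has entries in $(y)^m$, and $g^L=\sum y_i^N$. We grade $\Theta_i$ by the degree in $y$ plus $i/L$, which makes $g$ homogeneous of degree $N/L$. For $0<j<L$, the restriction of $g^j$ to each $\Theta_i$ is $\theta^b$, with $b$ equal to $jm$ or $jm+1$. Define
$$p(j;q,m)=\frac{\dim\coker\big(g^j\mbox{ on }A_q\otimes_A\Theta\big)}{\dim\,(A_q\otimes_A\Theta)}.$$

\subsubsection{Rigidity}

\begin{lem}\label{rigidlem} Let $C$ be a finite direct sum of copies of $A_q\otimes_A\Theta$, with $q\leq N$. Let $g'$ be a linear operator on $C$ such that $g'^L=0$, and such that $g'-g$ raises degrees by at least $m+3$. Then $\rk g'^j=\rk g^j$ for all $0<j<L$.
\end{lem}
\begin{proof}
Consider the 2-periodic complex whose terms are two copies of $C$ and whose differentials are $g^j$ and $g^{L-j}$. Its homology groups are
$$H'=\ker g^j/\im g^{L-j},\qquad H''=\ker g^{L-j}/\im g^j.$$
Apply Lemma \ref{windowlem}(1) on each $\Theta_i$, remembering that the degrees have been shifted by $i/L\in[0,1)$. We find that $H'$ and $H''$ live in the ranges
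$$\Big[c-\tfrac{jm}{2},\;c+\tfrac{(L-j)m}{2}+1\Big)\qquad\mbox{and}\qquad \Big[c-\tfrac{(L-j)m}{2},\;c+\tfrac{jm}{2}+1\Big)$$
respectively. So a map $H'\to H''$ that raises degrees by at least $jm+1$ is zero, and so is a map $H''\to H'$ that raises degrees by at least $(L-j)m+1$.

Now perturb the differentials to $g'^j$ and $g'^{L-j}$. Since $m+3\geq N/L+2$, the difference $g'^j-g^j$ raises degrees by at least $jN/L+2$, and similarly for $L-j$. Choose a homogeneous contraction of the original complex. The two components of its homotopy have degrees $-jN/L$ and $-(L-j)N/L$. So in the notation of (\ref{hpl}), the operator $\kappa\eta$ raises degrees by at least 2, and is nilpotent. The two components of the induced differential on $H'\oplus H''$ raise degrees by at least $jN/L+2$ and $(L-j)N/L+2$. Therefore they vanish.

The two complexes thus have homology of the same dimension, which says that
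$$\rk g'^j+\rk g'^{L-j}=\rk g^j+\rk g^{L-j}.$$
On the other hand $g^j$ is the leading term of $g'^j$, so $\rk g'^j\geq\rk g^j$, and the same holds for $L-j$. Both inequalities must be equalities.
\end{proof}

\begin{prop}\label{keyprop} Let $P$ be a finite free $A_q$-module, with $q\leq N$. Let $T$ be an $A_q$-linear endomorphism of $P$ with $T^L=0$, having entries in $(y)^{m+3}$. Then for $0<j<L$ we have
$$\dim\coker T^j\;\geq\; p(j;q,m)\,\dim P.$$
\end{prop}
\begin{proof}
Let $\omega\in k$ be a root of the $L$th cyclotomic polynomial. This polynomial divides the Gaussian binomial coefficients $\binom{L}{i}$, for $0<i<L$, as polynomials over $\Z$. So in any characteristic, two operators with $vu=\omega uv$ satisfy $(u+v)^L=u^L+v^L$.

Let $\sigma$ act on $\Theta_i$ as $\omega^i$, so $\sigma g=\omega g\sigma$. On $C=P\otimes_A\Theta$ consider the pencil of operators
$$G_s=s(1\otimes g)+T\otimes\sigma,\qquad s\in k.$$
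Both terms have $L$th power zero, so $G_s^L=0$. When $s\neq 0$ we can apply Lemma \ref{rigidlem} to $g'=s^{-1}G_s$, and we get $\rk G_s^j=\rk g^j$. Rank is lower semi-continuous, so
$$\rk\,(T^j\otimes\sigma^j)=\rk G_0^j\leq\rk g^j.$$
The cokernel of $T^j\otimes\sigma^j$ is a sum of $LN^n$ copies of $\coker T^j$, and $C$ is a sum of $LN^n$ copies of $P$. The claim follows.
\end{proof}

\subsubsection{The limit}

\begin{defn} Let $S$ be a sum of $n$ independent random variables, each uniformly distributed on $[-\frac12,\frac12]$. We write $P_n(j,L)$ for the probability that $S$ lies within distance $j/2$ of a multiple of $L$.
\end{defn}

\begin{lem}\label{limitlem} If $q,m\to\infty$ with $m/q\to 1$, then $p(j;q,m)\to P_n(j,L)$. Moreover
$$2P_n(1,2)-1=\epsilon_n>(2/\pi)^n.$$
\end{lem}
\begin{proof}
By Lemma \ref{windowlem}(2), the ratio of $\dim\coker\theta^b$ to $\dim(A_q\otimes\Gamma)$ is the probability that $\alpha_1+\dots+\alpha_n\in B+N\Z$, where the $\alpha_i$ are chosen independently and uniformly from $\{0,\dots,q-1\}$. Subtract $c$ and divide by $q$. For $b=jm$ or $jm+1$ we have $b/q\to j$, and also $N/q\to L$. So these probabilities converge to $P_n(j,L)$, and $p(j;q,m)$ is an average of them.

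The number $2P_n(1,2)-1$ is the expectation of the sign of $\cos\pi S$. We have the Fourier series
$$\operatorname{sgn}\cos\pi x=\frac4\pi\sum_{i\geq 0}\frac{(-1)^i}{2i+1}\cos\,(2i+1)\pi x,$$
whose partial sums are uniformly bounded. The expectation of $\cos\,(2i+1)\pi S$ is $\big(2(-1)^i/((2i+1)\pi)\big)^n$. Hence
$$2P_n(1,2)-1=2\Big(\frac2\pi\Big)^{n+1}\sum_{i\geq0}\Big(\frac{(-1)^i}{2i+1}\Big)^{n+1}.$$
This is Euler's formula for the Taylor coefficients of $\sec+\tan$ (e.g. \cite{elkies}). The sum is at least $26/27$, which exceeds $\pi/4$, and this gives the inequality.
\end{proof}

\subsection{The main inequalities}

We now use Frobenius to move from an arbitrary ideal to the situation of Prop. \ref{keyprop}.

\begin{thm}\label{jordanthm} Let $I\subset R$ be an $\m$-primary ideal, and let $J$ be a reduction of $I$ generated by a system of parameters. Let $P$ be a finite free $R/J$-module, and let $T$ be an endomorphism of $P$ with entries in $I$ such that $T^L=0$. Then for $0<j<L$ we have
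$$\ell(\coker T^j)\;\geq\;P_n(j,L)\,\ell(P).$$
\end{thm}
\begin{proof}
Assume that $R=k[[x_1,\dots,x_n]]$ with $k$ algebraically closed. Write $J=(y_1,\dots,y_n)$, and choose $t\geq1$ with $I^{t+1}=JI^t$.

Suppose first that $k$ has characteristic $p>0$. Let $q$ be a power of $p$, and let $\varphi:R\to R$ be the $q$th power map. It is flat, and $\varphi^*$ multiplies lengths by $q^n$. So pulling back along $\varphi$ does not change the ratio $\ell(\coker T^j)/\ell(P)$.

The module $\varphi^*P$ is free over $R/(y_1^q,\dots,y_n^q)$. Since $R$ is finite and free over $k[[y_1,\dots,y_n]]$, it follows that $\varphi^*P$ is free over $A_q$. The operator $\varphi^*T$ has entries in $I^q$, so by (\ref{reduction}) its image lies in $J^{q-t}\varphi^*P$. In other words, as an $A_q$-linear map it has entries in $(y)^{q-t}$.

Choose $m\in\{q-t-4,\;q-t-3\}$ such that $N=Lm+1$ is prime to $p$. For large $q$ we have $m\geq 1$ and $q\leq N$, so Prop. \ref{keyprop} applies and gives
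$$\ell(\coker T^j)\geq p(j;q,m)\,\ell(P).$$
Now let $q\to\infty$ and use Lemma \ref{limitlem}.

Suppose now that $k$ has characteristic zero. Choose $d$ with $\m^d\subset JI^t$. Changing the generators of $J$ and $I$, and the entries of $T$, by elements of $\m^{d+1}$ has no effect, so we may take them all to be polynomials. Our hypotheses are the inclusions
$$\m^d\subset JI^t,\qquad J\subset I\subset\m,\qquad I^{t+1}\subset JI^t,$$
together with the statements that the entries of $T$ lie in $I$ and that the entries of $T^L$ lie in $J$. Modulo $\m^{d+1}$ these are witnessed by finitely many polynomial identities. Conversely, over any field, such identities imply the hypotheses themselves. The first inclusion follows by Nakayama's lemma, and then $\m^{d+1}$ is contained in all the ideals concerned.

The lengths $\ell(P)$ and $\ell(\coker T^j)$ are the dimensions of the cokernels of two finite matrices over $k$, built from the coefficients of our polynomials. Take a finitely generated subring of $k$ that contains all the coefficients in our identities, and the inverses of the non-zero minors of these two matrices. Reducing modulo a maximal ideal of this subring gives an instance of the theorem over a finite field, with the same two lengths. So the result follows from the first case.
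\end{proof}

\begin{thm}\label{mainthm} Let $(F,D)$ be a finite free differential module over $R$, and suppose that $D$ has entries in an $\m$-primary ideal $I$. Then
$$h(F)\;\geq\;\frac{\epsilon_n}{2^n}\,\rk(F)\,e(I).$$
\end{thm}
\begin{proof}
After extending the residue field, choose a reduction $J$ of $I$ generated by a system of parameters. Then $P=F/JF$ has length $\rk(F)\,e(I)$. By Lemma \ref{cutlem}, Theorem \ref{jordanthm} with $L=2$, and Lemma \ref{limitlem}, we have
$$2^nh(F)\;\geq\; h(P)\;=\;2\ell(P/DP)-\ell(P)\;\geq\;\epsilon_n\,\ell(P).\qedhere$$
\end{proof}

\begin{eg} For $n=1,2,3,4$ the constants are $\frac12,\frac18,\frac1{24},\frac5{384}$. When $n=1$ we get equality for any Koszul complex $R\xrightarrow{\,y\,}R$. When $n=2$ we get equality for the differential module
$$D=\begin{pmatrix} xy&-x^2\\ y^2&-xy\end{pmatrix}$$
from \cite{ABI}. This has rank 2 and homology $k$, and $e(\m^2)=4$.
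\end{eg}

\subsection{Sharpness}\label{sharpsect}

The operator that we used to prove these inequalities also shows that they are optimal. Fix any system of parameters $y_1,\dots,y_n$ in $R$, and put
$$J=(y_1,\dots,y_n),\qquad J_m=(y_1^m,\dots,y_n^m).$$
Then $J_m$ is a reduction of $J^m$, and $e(J^m)=\ell(R/J_m)$.

The Fermat operator is defined over a finite extension of the prime field. We can restrict scalars from that extension, which multiplies all ranks and lengths by its degree. So the constructions below can be made over any $R$, and to compute the ratios we may assume that $R$ contains $k$.

\begin{prop}\label{sharpprop} For every $R$, the constants in Theorems \ref{jordanthm} and \ref{mainthm} are the largest possible. In Theorem \ref{mainthm} this remains true if we only allow $\Z_2$-graded complexes, or only bounded complexes.
\end{prop}
\begin{proof}
Let $P=(R/J_m)\otimes_A\Theta$ and $T=g$. Then $T$ has entries in $J^m$, and $T^L=0$. The ring $R/J_m$ is free over $A_m$, so
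$$\ell(\coker T^j)/\ell(P)=p(j;m,m).$$
This tends to $P_n(j,L)$, so Theorem \ref{jordanthm} is sharp.

Now set $L=2$, so $N=2m+1$ and $\Theta$ is a matrix factorization of $\sum y_i^N$. Let $K$ be the exterior algebra over $R$ on generators $e_1,\dots,e_n$, with the two operators
$$\partial=\sum_i y_i^m\frac{\partial}{\partial e_i},\qquad \partial'=-\sum_i y_i^{m+1}e_i\wedge.$$
Then $(K,\partial+\partial')$ is a matrix factorization of $-\sum y_i^N$. So
$$F_m=K\otimes_A\Theta$$
is a $\Z_2$-graded complex of rank $2^n\rk\Theta$, with entries in $J^m$.

We compute its homology by treating everything except $\partial$ as a perturbation. The homology of $\partial$ is $P$, placed in exterior degree zero, and we can choose a $k$-linear contraction whose homotopy raises exterior degree by one. The perturbation never lowers exterior degree. So $\kappa\eta$ is nilpotent, only the first term of (\ref{hpl}) survives, and $H(F_m)=H(P,g)$. Since $\ell(P)=\rk(\Theta)\,e(J^m)$, we get
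\begin{equation}\label{sharpratio}
\frac{h(F_m)}{\rk(F_m)\,e(J^m)}=\frac{2p(1;m,m)-1}{2^n}\;\longrightarrow\;\frac{\epsilon_n}{2^n}.
\end{equation}

Finally we make a bounded complex. Unroll $F_m$ into a 2-periodic complex, keep $2s$ consecutive terms, and tensor with the Koszul complex on $y_1^m,\dots,y_n^m$. The result $G$ has rank $2^ns\,\rk F_m$ and entries in $J^m$. It is quasi-isomorphic to $2s$ consecutive terms of $F_m/J_mF_m$. Away from the two ends its homology is that of the periodic complex, so by Lemma \ref{cutlem}
$$h(G)\leq s\,h(F_m/J_mF_m)+O(1)\leq 2^ns\,h(F_m)+O(1)$$
as $s\to\infty$. Letting $s$ and then $m$ tend to infinity, we approach the same constant.
\end{proof}

\section{Landau-Ginzburg B-models}

\subsection{The open state spaces}

Let $X$ be a smooth affine variety of dimension $n\geq1$ over an algebraically closed field $k$, and let $W\in\cO_X$.

\begin{defn} A \emph{B-brane} on $(X,W)$ is a $\Z_2$-graded vector bundle $M$ with an odd endomorphism $D_M$ such that $D_M^2=W$. The \emph{open state space} between two B-branes is the homology of $\Hom(M,M')$, with respect to the differential
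$$f\mapsto D_{M'}f-(-1)^{|f|}fD_M.$$
\end{defn}

If the model has an R-charge, as in \cite{segal}, then its $\Z$-graded branes give examples by reducing the grading modulo 2. This does not change the total dimension of the state space.

Over the local ring at a point $x\in X$, we can remove the units from the matrix $D_M$ by splitting off contractible summands. What remains is the \emph{minimal model} of $M$ at $x$. We write $r_x(M)$ for its total rank, and $I_x(M)$ for the ideal generated by its entries. If $r_x(M)\neq0$ then differentiating $D_M^2=W$ shows that $I_x(M)$ contains the partial derivatives of $W$. So at an isolated critical point this ideal has finite colength.

\begin{cor}\label{opencor} Suppose that $W$ has isolated critical points. Then any two B-branes satisfy
$$\dim H\big(\Hom(M,M')\big)\;\geq\;\frac{\epsilon_n}{2^n}\sum_x r_x(M)\,r_x(M')\;e\big(I_x(M)+I_x(M')\big),$$
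where the sum is over the points at which both ranks are non-zero. For every $n$ and every $k$, the constant is the largest one valid for all models.
\end{cor}
\begin{proof}
At $x$, the complex $\Hom(M,M')$ is homotopy equivalent to the complex of maps between the minimal models. This is free of rank $r_x(M)r_x(M')$, with entries in $I_x(M)+I_x(M')$, so Theorem \ref{mainthm} applies.

For sharpness take $X=\mathbb{A}^n$ and $W=\sum y_i^N$, with $N=2m+1$ invertible in $k$. The complex $F_m$ from Section \ref{sharpsect} is $\Hom(K^\vee,\Theta)$, and the entries of these two branes generate an ideal lying between $J_m$ and $J^m$. Now use (\ref{sharpratio}).
\end{proof}

For example, if both differentials vanish to order at least $a\geq1$ at some point, then there are at least $(a/\pi)^n\rk M\,\rk M'$ open states.

\begin{rem} The hypothesis on $W$ is only there to make the numbers finite. In general one can apply Theorem \ref{mainthm} at the generic point of any component of the support of the open state space that has positive codimension, with $n$ replaced by that codimension.
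\end{rem}

\subsection{The closed state space}

Suppose that $k$ has characteristic zero, and that $x$ is an isolated critical point with $W(x)=0$. Let $J$ be the ideal of partial derivatives of $W$ in $R=\cO_{X,x}$. The contribution of $x$ to the closed state space is the Jacobi ring $R/J$, of dimension $\mu$. The superpotential acts on it nilpotently, and the cokernel of this operator has dimension $\tau$, the Tjurina number.

\begin{cor}\label{closedcor} If $W^L\in J$, then for $0<j<L$ we have
$$\dim R/(J,W^j)\;\geq\;P_n(j,L)\,\mu.$$
In particular $\tau\geq P_n(1,L)\,\mu$, and if $W^2\in J$ then $\tau\geq\frac12(1+\epsilon_n)\,\mu$.
\end{cor}
\begin{proof}
The element $W$ is integral over $J$ \cite[Sect. 7.1]{HS}, so $J$ is a reduction of $I=J+(W)$. Apply Theorem \ref{jordanthm} to multiplication by $W$ on $R/J$.
\end{proof}

The bound that depends on $L$ alone is $\tau\geq\mu/L$, as used by Liu \cite{liu}. Bounds that depend on $n$ alone are also known. For $n=2$ and $n=3$ our corollary gives $\mu/\tau\leq 4/3$ and $\mu/\tau\leq 3/2$. The first was asked about by Dimca and Greuel \cite{DG}, and proved in its strict form by Almir\'on \cite{almiron}. A sharp bound in every dimension has recently been obtained by Ma and Zuo, see the account in \cite{FGRS}. What Corollary \ref{closedcor} adds is a bound that uses $n$ and $L$ together, and that applies to all the powers of $W$. We do not know whether it is sharp for Jacobi rings.

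\subsection{Ranks of branes}

We finish by explaining how a lower bound on open states leads to a lower bound on ranks. The construction comes from VandeBogert's proof of Carlsson's conjecture \cite{vdb}. His argument needs a differential module with a finite flag, which a brane need not provide, so we compare with multiplicities instead.

Let $k$ have characteristic two, and let $M$ be a non-zero minimal brane over $R=\cO_{X,x}$, where $x$ is an isolated critical point. Write $r$ for its total rank and $I$ for its ideal of entries. Let $\mathfrak{a}$ be the ideal of functions that act on $M$ null-homotopically. It contains the partial derivatives of $W$, and is contained in $I$.

\begin{cor} In this situation $r^3\geq 4^n\epsilon_n\;e(I)/e(\mathfrak{a})$.
\end{cor}
\begin{proof}
We use the following form of semi-continuity, as in \cite[Sect. 2]{vdb}. Let $G$ be a finite free differential module over $R[u]$ with $h(G/uG)$ finite, and put $R'=R[u]_{\m R[u]}$. Then $h(G\otimes R')\leq h(G/uG)$. Indeed, let $H$ be the localization of $H(G)$ at $(\m,u)$. Then $H/uH$ embeds in $H(G/uG)$, and $\ell(H\otimes R')\leq e(u;H)\leq\ell(H/uH)$.

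Since $2W=0$, the module $M\otimes M$ carries the differential $d=D_M\otimes1+1\otimes D_M$. Let $\nu$ be the sum of the identity and the transposition, and deform $d$ to $d+u\nu$. If $e_1,\dots,e_r$ is a basis of $M$, then the homology of $\nu$ is free on the classes of the $e_i\otimes e_i$. So by the perturbation lemma the deformed module is homotopy equivalent, over $R'$, to a free differential module $\cT M$ of rank $r$. The first term of (\ref{hpl}) vanishes, because $d(e_i\otimes e_i)=\nu(D_Me_i\otimes e_i)$. Hence $\cT M$ has entries in $I^2$.

Repeating this with a new variable, we get $\cT\cT M$, of rank $r$ and with entries in $I^4$. Also $\cT M\otimes\cT M$ is homotopy equivalent to a deformation of $M^{\otimes4}$. Theorem \ref{mainthm} and semi-continuity now give
$$2^{-n}\epsilon_n\,r\,4^ne(I)\;\leq\; h(\cT\cT M)\;\leq\; h(\cT M\otimes\cT M)\;\leq\; h(M^{\otimes4}).$$

Finally let $z_1,\dots,z_n$ generate a reduction of $\mathfrak{a}$. Each $z_i$ acts null-homotopically on $M^{\otimes 4}$, so tensoring with their Koszul complex produces $2^n$ copies of $M^{\otimes4}$. Therefore
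$$2^nh(M^{\otimes4})=h\big(M^{\otimes4}\otimes R/(z)\big)\leq r^4e(\mathfrak{a}).\qedhere$$
\end{proof}

When $I$ and $\mathfrak{a}$ have the same integral closure this gives $r>(8/\pi)^{n/3}>1.365^n$, whereas the conjecture of \cite{BGS} predicts the base $\sqrt2$. In general we have no control over the ratio $e(I)/e(\mathfrak{a})$, and the conjecture remains open.

\end{document}
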